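\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{parskip}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Blow-up sets]{Counterexamples for two questions of Brezis and V\'azquez on the blow-up set of the extremal solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the extremal solution of $-\Delta u=\lambda f(u)$, with $f$ convex, can blow up at arbitrarily many separate places in a smooth uniformly convex domain of high dimension. Brezis and V\'azquez had asked whether the blow-up set in a convex domain is a single point. They also asked whether it is finite in a general domain, and we answer this in the negative as well: for $f(u)=e^u$, every compact connected real-analytic submanifold of codimension at least $10$ is the blow-up set for a suitable thin tube around it. The number $10$ is optimal.
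\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a smooth bounded domain. We study the problem
\begin{equation}\label{eq:main}
\begin{cases}
-\Delta u=\lambda f(u) & \text{in }\Omega,\\
u=0 & \text{on }\p\Omega,
\end{cases}
\end{equation}
where $u\ge0$, $\lambda>0$, and
\begin{equation}\label{eq:class}
f\in C^\infty([0,\infty))\text{ is positive, increasing and convex, and } \lim_{u\to\infty}f(u)/u=\infty .
\end{equation}
There is a number $\lambda^*=\lambda^*(\Omega)\in(0,\infty)$ such that \eqref{eq:main} has a minimal classical solution $u_\lambda$ for $\lambda<\lambda^*$ and no classical solution for $\lambda>\lambda^*$. As $\lambda\uparrow\lambda^*$, the functions $u_\lambda$ increase to a weak solution $u^*$, called the \emph{extremal solution} (see \cite{BV} for these facts). Its \emph{blow-up set} $\Sigma(\Omega)$ consists of the points of $\ol\Omega$ near which $u^*$ is unbounded. In combustion theory $u_\lambda$ is the steady temperature of a reacting material, so blow-up points are hot spots that become infinitely hot at the explosion threshold.

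Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} proved that $\Sigma(\Omega)$ is empty when $n\le9$. When $n\ge10$ and $f(u)=e^u$, the extremal solution of the unit ball is $-2\log|x|$ \cite{JL}. Brezis and V\'azquez asked how far this example is typical. We paraphrase two of their questions; see the open problems in \cite{BV} and \cite{Brezis}.

\begin{question}[Brezis--V\'azquez]\label{q:convex}
Suppose that $\Omega$ is convex and $u^*$ is unbounded. Is $\Sigma(\Omega)$ a single point?
\end{question}

Several results point toward a positive answer. D\'avila and Dupaigne \cite{DD} obtained one for $f(u)=e^u$ in small perturbations of the ball when $n\ge 11$. Cabr\'e and Chanillo \cite{CC} showed that $u_\lambda$ has only one critical point when $\Omega$ is uniformly convex and is either planar or a domain of revolution. Nevertheless, the answer is negative.

\begin{thm}\label{thm:convex}
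For each integer $N\ge2$ there are a function $f$ satisfying \eqref{eq:class} and an integer $n_0$ with the following property. For every $n\ge n_0$ there is a smooth, bounded, uniformly convex domain $\Omega\subset\R^n$ (one of the domains \eqref{eq:domain} below) such that $\Sigma(\Omega)$ has at least $N$ connected components.
\end{thm}

The closest negative result that we know is due to Zhang \cite{Zhang}, who found minimal solutions with nonconvex superlevel sets in uniformly convex planar domains. Those solutions still have a single maximum, and they cannot blow up. Other recent work addresses the question of whether $\Sigma(\Omega)$ can be made nonempty by a choice of $f$, for thin ellipsoids \cite{YZ} and for general convex domains \cite{Prescribed}. We point out two limitations of Theorem \ref{thm:convex}: the dimension $n_0$ is large and depends on $N$, and $f$ is built for the purpose. We do not decide Question \ref{q:convex} for the particular function $e^u$.

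The plan of the proof, which occupies Section \ref{sec:convex}, comes from the counterexamples of Edwards, Lundberg and Ramachandran \cite{ELR} to Magnanini's conjecture. They start from a tube along which the height of the torsion function is constant to leading order, and they raise it at chosen places by a lower-order geometric effect. A hyperbolic cosine barrier then shows that each part of the tube follows its own model, so that the raised places are cut off from each other. Their tube is bent, which we cannot allow. We replace it by a \emph{uniformly convex} profile along which the height is constant to leading order (Lemma \ref{lem:ridge}). Such a profile can be given small ripples without losing convexity, and this produces alternating hot and cold cross-sections. We choose $f$ so that only the hot sections ignite. Then we add many extra variables. An estimate that is uniform in their number (Proposition \ref{prop:bound}) shows that the branch $u_\lambda$ must end in a singularity, and a singular version of the barrier in \cite{ELR} keeps the singularity out of the cold sections. Finally, a topological argument tunes the ripples so that all the hot parts blow up at the same value of $\lambda$.

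Three other ingredients are borrowed. The variable thickness of a thin domain acts as a potential, as in \cite{FS}. A radial variable in high dimension acts as a time variable; see \cite{Davey}, and see \cite{dDP} for a use of high dimensions to build convex counterexamples to the Neumann hot spots conjecture. The proof of Proposition \ref{prop:bound} follows the rescaling method of \cite{GS}.

Our second result concerns the size of the blow-up set when convexity is dropped. For the exponential nonlinearity there is the following upper bound \cite{Wang}. Dimension bounds for general convex nonlinearities were recently obtained by Figalli and Franceschini \cite{FF}.

\begin{thm}[Wang]\label{thm:Wang}
If $f(u)=e^u$ and $n\ge10$, then $\Sigma(\Omega)\cap\Omega$ has Hausdorff dimension at most $n-10$.
\end{thm}

The second question proposes much more.

\begin{question}[Brezis--V\'azquez]\label{q:finite}
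Is $\Sigma(\Omega)$ finite for every smooth bounded domain $\Omega$?
\end{question}

Adding dummy variables to the solution in the ball gives a stable solution that is singular on a subspace, but its domain is an infinite cylinder. Solutions singular on compact submanifolds were constructed by Mazzeo and Pacard \cite{MP} for pure powers, which do not satisfy \eqref{eq:class}. We are not aware of an earlier example of an extremal solution with infinitely many singular points in a bounded domain. We show that the blow-up set can be prescribed.

\begin{thm}[negative answer to Question \ref{q:finite}]\label{thm:tube}
Let $f(u)=e^u$, and let $S\subset\R^n$ be a compact connected real-analytic submanifold, without boundary, of codimension $m\ge10$. There are arbitrarily thin tubular neighborhoods $\Omega$ of $S$, with real-analytic boundary, such that $\Sigma(\Omega)=S$.
\end{thm}

For instance, every embedded analytic closed curve in $\R^{11}$ is a blow-up set. Taking $m=10$ shows that the bound in Theorem \ref{thm:Wang} is attained for every $n\ge10$, and that theorem shows in turn that $10$ cannot be lowered. The proof, in Section \ref{sec:tube}, runs the idea of \cite{ELR} backward. Since curvature tends to favor some points of the core of a tube over others, we correct the boundary of the tube so that this effect cancels exactly.

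\section{Convex domains with many blow-up points (negative answer to Question \ref{q:convex})}\label{sec:convex}

We begin with the model problem that takes the place of the strip and the annulus of \cite{ELR}. Let
\[
\HH=-\Delta+|z|^2-k,\qquad z\in\R^k .
\]
Since $\HH e^{-|z|^2/2}=0$, the operator $\HH+\eta$ obeys the maximum principle on bounded sets for $\eta\ge0$. Let $v_{\eta,L}>0$ be the solution of
\[
(\HH+\eta)v=1\quad\text{in }\{|z|<L\},\qquad v=0\quad\text{on }\{|z|=L\}.
\]
It is radial. On the half-ball where $z_1>0$ we have $(\HH+\eta)\p_1v=-2z_1v\le0$, and $\p_1v\le0$ on the boundary, so $v$ is radially nonincreasing. Put
\[
\mu(\eta,L)=\max v_{\eta,L}=v_{\eta,L}(0).
\]
The function $\mu$ is smooth and increasing in $L$. It satisfies $\p_\eta\mu<0$, and it tends to $0$ as $\eta\to\infty$. The next lemma says that one of its level curves bends the wrong way.

\begin{lemma}\label{lem:ridge}
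Let $k$ be sufficiently large and let $M=2^{k/2}$. There are an interval $I=[a,b]$, with $1<a<b$, and a smooth function $\Theta>0$ on $I$ such that
\[
\Theta''(s)>0\quad\text{and}\quad\mu(\Theta(s),s)=M\qquad\text{for all }s\in I.
\]
\end{lemma}

\begin{proof}[Proof of Lemma]
Let $L_0=\sqrt{3k/4}$, $L_1=\sqrt{4k/5}$ and $L_2=k^2$. When $\eta=0$, the radial equation for $e^{|z|^2/2}v$ can be integrated, and it gives
\[
\mu(0,L)=\int_0^Lt^{1-k}e^{t^2}\int_0^ts^{k-1}e^{-s^2/2}\,ds\,dt\ge\frac{e^{L^2/2}-1}{k}.
\]
As $3/4>\log2$, we have $\mu(0,L)>M$ for $L\ge L_0$. Hence $\mu(\Theta(L),L)=M$ defines a smooth positive function $\Theta$ on $[L_0,\infty)$. It is enough to show that $\Theta$ is not concave.

Let $P(t,z)$ solve $\p_tP+\HH P=0$ in $\{|z|<L\}$ with initial value $1$ and boundary value $0$. Then $\mu(\eta,L)=\int_0^\infty e^{-\eta t}P(t,0)\,dt$. For $0<\sigma_0<1$, the same equation has the solution
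\[
G(t,z)=\left(\frac{1+\sigma(t)}{1+\sigma_0}\right)^{k/2}e^{-\sigma(t)|z|^2/2},\qquad \sigma'=2(1-\sigma^2),\quad\sigma(0)=\sigma_0 .
\]
Here $\max\{\sigma_0,\tanh2t\}\le\sigma(t)<1$.

First take $L=L_1$ and $\sigma_0=1/4$. By comparison, $P\le e^{k/10}G$, so
$\mu(\eta,L_1)\le\eta^{-1}M\left(\frac45e^{1/5}\right)^{k/2}$. Therefore
\begin{equation}\label{eq:small}
\Theta(L_1)\le(0.98)^{k/2}.
\end{equation}
Next take $L=L_2$ and $\sigma_0=1/k$. The function $e^{kt}$ is a supersolution, and $G\le Me^{-k^3/2}$ for $|z|=L_2$. Thus $P\ge G-Me^{kt-k^3/2}$. For $k\le t\le2k$ we have $\sigma(t)\ge1-1/k$, which gives $P(t,0)\ge(e^{-3/4}-o(1))M\ge M/3$. Hence $\mu(1/k,L_2)\ge ke^{-2}M/3>M$, that is, $\Theta(L_2)>1/k$.

If $\Theta$ were concave, we would get
\[
\Theta(L_1)\ge\frac{L_1-L_0}{L_2-L_0}\,\Theta(L_2)\ge k^{-3},
\]
which contradicts \eqref{eq:small} for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
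Fix $k$, $M$, $I$ and $\Theta$ as in Lemma \ref{lem:ridge}, and put $\nu=k+2$. Points of $\R^\nu$ are written $w=(z,\xi,y)\in\R^k\times\R\times\R$. We first build a convex tube in $\R^\nu$ that is thin in $\xi$ and long in $y$. The final domain is a rounded product of this tube with a large ball of $\R^m$.

The parameters are chosen in this order: the size $\delta$ of the ripples, the thickness $\e$, the function $f$, the ratio $T=R^2/m$ where $2R$ is the radius of the ball, the dimension $m$, the length $\ell$, and the rounding.

\subsection*{Step 1 (A convex tube with hot and cold sections)}

For small $\e>0$ define
\[
h_\eta(z)=1-\frac{\e^2}{2}\left(|z|^2-k+\eta\right),\qquad
\omega(\eta,L)=\left\{(z,\xi):|z|<L,\ |\xi|<\frac\pi2\,\e h_\eta(z)\right\}.
\]

\begin{lemma}\label{lem:slab}
Let $(\eta,L)$ range over a compact subset of $(0,\infty)^2$. For small $\e$, the first Dirichlet eigenvalue of $\omega=\omega(\eta,L)$ exceeds $\e^{-2}$, and the solution $\psi_\omega>0$ of
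\[
-\Delta\psi=\frac\pi4+\e^{-2}\psi\quad\text{in }\omega,\qquad\psi=0\quad\text{on }\p\omega
\]
satisfies $\max\psi_\omega=\mu(\eta,L)+O(\e^2)$, uniformly in $(\eta,L)$.
\end{lemma}

\begin{proof}[Proof of Lemma]
Let $\theta=\xi/(\e h_\eta(z))\in(-\pi/2,\pi/2)$. For $j=0,1$ set
\[
q_j(\theta)=\frac12\theta\sin\theta-\frac\pi4+j\cos\theta,\qquad
\Psi_j=v_{\eta,L}(z)\cos\theta+\e^2q_j(\theta).
\]
Then $-q_j''-q_j=\frac\pi4-\cos\theta$, $q_j(\pm\pi/2)=0$, and $q_0\le0\le q_1$. The first and second $z$-derivatives of $\theta$ are $O(\e^2)$, and $(\e h_\eta)^{-2}=\e^{-2}+|z|^2-k+\eta+O(\e^2)$. Hence
\[
(-\Delta-\e^{-2})\Psi_j=\cos\theta\,(\HH+\eta)v_{\eta,L}-q_j''-q_j+O(\e^2)=\frac\pi4+O(\e^2).
\]
The first eigenvalue is at least $\inf(-\Delta\Psi_1/\Psi_1)$, which exceeds $\e^{-2}$ because $\Psi_1$ is positive and bounded. So the maximum principle applies. Since $\Psi_0\le0\le\Psi_1$ on $\p\omega$, it gives $(1-C\e^2)\Psi_0\le\psi_\omega\le(1+C\e^2)\Psi_1$.
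\end{proof}

Choose disjoint closed intervals $I_1,\dots,I_N\subset(a,b)$, points $s_i\in I_i$, and smooth functions $0\le\zeta_i\le1$ supported in $I_i$ with $\zeta_i(s_i)=1$. Let $\TT=\{\tau\in[0,1]^N:\sum\tau_i=1\}$. For $\tau\in\TT$ put
\[
\eta_\tau=\Theta+\delta-2N\delta\sum_{i=1}^N\tau_i\zeta_i .
\]
Fix $\delta>0$ so small that every $\eta_\tau$ is positive and convex on $I$. This is where we use $\Theta''>0$.

We call $s\in I$ \emph{cold} for $\tau$ if $\sum\tau_i\zeta_i(s)=0$. Fix $\gamma>0$ so small that $\mu(\Theta(s)+\delta/2,s+\gamma)<M$ on $I$, and that $|\eta_\tau(s)-\eta_\tau(s')|\le\delta/2$ for all $\tau$ whenever $|s-s'|\le\gamma$. Our model sections are
\[
\omega_i^{\rm hot}=\omega(\Theta(s_i)-\delta,s_i),\qquad \omega_s^{\rm cold}=\omega(\Theta(s)+\delta/2,s+\gamma).
\]
By Lemma \ref{lem:slab} we can fix $\e\in(0,1)$ so that
\begin{equation}\label{eq:hotcold}
\max\psi_{\omega_s^{\rm cold}}<M<\max\psi_{\omega_i^{\rm hot}}\qquad\text{for all }s\in I\text{ and all }i,
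\end{equation}
and so that $1/2\le h_\eta\le3/2$ on all the sections that occur. The tube is
\[
D_{\tau,\ell}=\left\{(z,\xi,y):\ s=y/\ell\in(a,b),\ (z,\xi)\in\omega(\eta_\tau(s),s)\right\}.
\]
It is convex because $\eta_\tau$ is convex. By the choice of $\gamma$,
\begin{equation}\label{eq:neck}
D_{\tau,\ell}\cap\{|y-\ell s|<\gamma\ell\}\subset\omega_s^{\rm cold}\times\R\qquad\text{if $s$ is cold for $\tau$.}
\end{equation}

Next we cut a bounded piece out of each hot cylinder. For a small $t>0$ let
\[
\varphi_i=(1-t)\left(\psi_{\omega_i^{\rm hot}}\cos ty-t^2\right),\qquad
Q_i=\{w\in\omega_i^{\rm hot}\times(-\tfrac{\pi}{2t},\tfrac{\pi}{2t}):\varphi_i(w)>0\}.
\]
Then $\ol{Q_i}$ is a compact subset of $\omega_i^{\rm hot}\times\R$, and $(-\Delta-\e^{-2})\varphi_i\le(1-t)(\frac\pi4+Ct^2)$ in $Q_i$. So we can fix $t$, and then $\lambda_0\in(0,1)$, such that for every $i$
\begin{equation}\label{eq:sub}
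\max\varphi_i>M,\qquad-\Delta\varphi_i\le\lambda_0\left(\frac\pi4+\e^{-2}\varphi_i\right)\quad\text{in }Q_i .
\end{equation}

Put $c_0=\e/4$ and $C_0=b+4$. Let $E_{\tau,\ell}$ be the union of
\begin{itemize}
\item the closed balls of radius $c_0$ centered at $(0,0,y)$, for $\ell a+1\le y\le\ell b-1$, and
\item the sets $\ol{Q_i}+(0,0,\ell s_i)$, for those $i$ with $\tau_i\ge1/N$.
\end{itemize}
There is always at least one such $i$, and for it $\eta_\tau(s_i)\le\Theta(s_i)-\delta$. Therefore $E_{\tau,\ell}\subset D_{\tau,\ell}$ for all $\tau$ once $\ell$ is large, and we consider only such $\ell$. Every point of $D_{\tau,\ell}$ is within distance $C_0$ of the center of one of the balls.

\subsection*{Step 2 (Choice of the nonlinearity)}

The growth rate of $f$ is dictated by the following standard Liouville property.

\begin{lemma}\label{lem:cone}
There is $p\in(1,2)$, depending only on $\nu$, $c_0$ and $C_0$, with the following property. If $e\in\R^\nu$, $|e|\le C_0$ and $c>0$, then no positive continuous function $V$ on the cone $\Gamma_e=\bigcup_{t>0}B(te,c_0t)$ satisfies $-\Delta V\ge cV^p$ in the sense of distributions.
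\end{lemma}

\begin{proof}[Proof of Lemma]
Let $B_t=B(te,c_0t/2)$. Suppose that $t\le t'\le(1+\frac{c_0}{8C_0})t$ and $w\in B_{t'}$. The ball $B(w,c_0t'/2)$ lies in $\Gamma_e$, and a fixed proportion of it lies in $B_t$. Since $V$ is superharmonic, $\inf_{B_{t'}}V$ is at least this proportion of $\inf_{B_t}V$. By iteration, $\inf_{B_t}V\ge c't^{-\Lambda}$ for $t\ge1$, where $c'>0$ and $\Lambda=\Lambda(\nu,c_0,C_0)$. On the other hand, $c\inf_{B_t}V^{p-1}$ cannot exceed the first eigenvalue $Ct^{-2}$ of $B_t$. These bounds conflict if $\Lambda(p-1)<2$.
\end{proof}

Fix this $p$, put $\alpha=2/(p-1)$, and define
\[
f(u)=\frac\pi4+\e^{-2}u+K\int_0^{(u-M)_+}e^{-1/t}\,t^{p-1}\,dt .
\]
For each $K>0$ this function satisfies \eqref{eq:class}, and
\begin{equation}\label{eq:growth}
c(1+u)^p\le f(u)\le C(1+u)^p,\qquad f'(u)\le C(1+u)^{p-1}.
\end{equation}
We fix $K$ so large that, for every $i$,
\begin{equation}\label{eq:ignite}
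\text{no nonnegative }V\in C^2(Q_i)\text{ satisfies }-\Delta V\ge\lambda_0f(V).
\end{equation}
To see that this is possible, note that such a $V$ satisfies $V\ge\varphi_i$, by \eqref{eq:sub} and the maximum principle. So $V\ge M'>M$ on a ball, where neither $M'$ nor the ball depends on $K$. Then $\lambda_0\inf_{u\ge M'}f(u)/u$ is at most the first eigenvalue of this ball, which is false for large $K$.

\subsection*{Step 3 (Extra dimensions force a singularity)}

Let $m\ge3$, $n=m+\nu$ and $R=\sqrt{Tm}$, with $T$ to be chosen shortly. Points of $\R^n$ are written $X=(x,w)$ with $x\in\R^m$, and $r=|x|$. We call a smooth convex domain $\Omega$ \emph{admissible} (for $\tau$ and $\ell$) if it is invariant under orthogonal transformations of $x$ and
\[
\{r\le R\}\times E_{\tau,\ell}\subset\Omega\subset\{r<2R\}\times D_{\tau,\ell}.
\]
By the symmetry theorem of Gidas, Ni and Nirenberg \cite{GNN}, $u_\lambda$ is then a function of $(r,w)$ that is nonincreasing in $r$. We extend $u_\lambda$ and $u^*$ by zero outside $\Omega$. Until $m$ is fixed, the constants $c$, $C$ do not depend on $m$, $\tau$, $\ell$, $\Omega$ or $\lambda$.

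We will average in $r$. Let $\chi(t)$ be a multiple of $\left((t-\frac12)(1-t)\right)^j$, where $j\ge2p/(p-1)$ is a fixed integer, normalized so that $\int_{1/2}^1\chi(t)\,t\,dt=1$. Then $|\chi'|+|\chi''|\le C\chi^{1/p}$ on $[\frac12,1]$. Given a radius $\rho$, write
\[
\ol g(w)=\int_{1/2}^1g(\rho t,w)\,\chi(t)\,t\,dt .
\]
Suppose that $u(r,w)\ge0$ is smooth for $\rho/2\le r\le\rho$. Since $\Delta_x=\p_r^2+\frac{m-1}r\p_r$, integration by parts and H\"older's inequality give
\begin{equation}\label{eq:average}
\left|\ol{\Delta u}-\Delta_w\ol u\right|
=\frac1{\rho^2}\left|\int_{1/2}^1u(\rho t,w)\left(t\chi''-(m-3)\chi'\right)dt\right|
\le\frac{Cm}{\rho^2}\left(\ol{u^p}\right)^{1/p}.
\end{equation}
It is essential that the factor here is $m$ rather than $m^2$.

Suppose that \eqref{eq:main} had a minimal classical solution $u$ with $\lambda=1$ in an admissible domain. Take $\rho=R$. By \eqref{eq:growth} we have $(\ol{u^p})^{1/p}\le C\,\ol{f(u)}$. So in the interior of $E_{\tau,\ell}$,
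\[
-\Delta_w\ol u\ge(1-C/T)\,\ol{f(u)}.
\]
Fix $T$ so that $1-C/T\ge\lambda_0$. Jensen's inequality then gives $-\Delta_w\ol u\ge\lambda_0f(\ol u)$, contrary to \eqref{eq:ignite}. Thus $\lambda^*\le1$. In the other direction, $1-\xi^2/9$ is a supersolution when $\lambda f(1)\le2/9$. Hence
\begin{equation}\label{eq:lambda}
c\le\lambda^*(\Omega)\le1\qquad\text{for all admissible }\Omega.
\end{equation}

\begin{prop}\label{prop:bound}
There is a constant $C$, independent of $m$, such that
\[
\lambda r^2(1+u_\lambda)^{p-1}\le Cm\quad\text{in }\Omega
\]
for all admissible $\Omega$ and all $\lambda<\lambda^*(\Omega)$.
\end{prop}

\begin{proof}[Proof of Proposition]
By monotonicity in $r$, it suffices to prove this for $r\le R$. If it fails, there are $m_j$, $\Omega_j$, $\lambda_j$ and minimal solutions $u_j$ for which the maximum of $\lambda_jr^2(1+u_j)^{p-1}$ over $\ol{\Omega_j}\cap\{r\le R\}$ is a number $R_j^2$ with $R_j^2/m_j\to\infty$. Let the maximum be attained at $(r_j,w_j)$, and put
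\[
U_j=1+u_j(r_j,w_j),\qquad\varrho_j=\frac{r_j}{R_j}=\left(\lambda_jU_j^{p-1}\right)^{-1/2},\qquad
v_j(r,w)=\frac{u_j(\varrho_jr,w_j+\varrho_jw)}{U_j}.
\]
Since $r_j^2\le Tm_j$ and $\lambda_j\le1$, we have $\varrho_j\to0$ and $U_j\to\infty$. So $v_j(R_j,0)\to1$. Maximality and monotonicity give
\begin{equation}\label{eq:vj}
0\le v_j\le\max\{1,(R_j/r)^\alpha\}.
\end{equation}
Where $v_j>0$ we have $-\Delta v_j=f(U_jv_j)/U_j^p$, and therefore
\begin{equation}\label{eq:vjeq}
c\,v_j^p\le-\Delta v_j\le C\qquad\text{in }\{v_j>0,\ r\ge R_j/2\}.
\end{equation}

\noindent\textbf{Claim.} There is $c_1>0$ such that, for large $j$, the convex set $G_j=\{w:v_j(R_j,w)>0\}$ contains $B(0,c_1)$.

Regard $v_j$ as a function of the $\nu+1$ variables $(r,w)$. Since $\p_rv_j\le0$, \eqref{eq:vjeq} implies $(\p_r^2+\Delta_w)v_j\ge-C$. This inequality persists, in the sense of distributions on $\{r>R_j/2\}$, for the extension by zero. So the mean of $v_j$ over the ball $B\subset\R^{\nu+1}$ with center $(R_j,0)$ and radius $2c_1$ is at least $1-Cc_1^2-o(1)$. By \eqref{eq:vj}, $v_j\le1+o(1)$ on $B$. Hence $v_j$ vanishes on a proportion at most $Cc_1^2+o(1)$ of $B$. If the convex set $\{v_j>0\}$ omitted a point within distance $c_1$ of the center, it would omit a half-space through that point, and so a fixed proportion of $B$. For small $c_1$ this is impossible, which proves the claim.

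By admissibility, $G_j$ also contains a ball $B(e_j/\varrho_j,c_0/\varrho_j)$ with $|e_j|\le C_0$. Pass to a subsequence with $e_j\to e$. By convexity, each compact subset of the connected open set $G=B(0,c_1)\cup\Gamma_e$ lies in $G_j$ for large $j$.

Now average with $\rho=R_j$. We have $0\le\ol{v_j}\le2^\alpha$ and $\ol{v_j}(0)\ge v_j(R_j,0)$. By \eqref{eq:average}, \eqref{eq:vjeq} and Jensen's inequality,
\[
c\,(\ol{v_j})^p-o(1)\le-\Delta_w\ol{v_j}\le C\qquad\text{in }G_j\subset\R^\nu .
\]
As $\nu$ is fixed, interior estimates give a subsequence of $\ol{v_j}$ that converges locally uniformly in $G$. The limit $V\ge0$ satisfies $V(0)\ge1$ and $-\Delta V\ge cV^p$. It is positive by the strong maximum principle, and this contradicts Lemma \ref{lem:cone}.
\end{proof}

Let $\beta=(m-2)/2$. Recall that $-\Delta r^{-\beta}=\beta^2r^{-\beta-2}$, and recall Hardy's inequality
\begin{equation}\label{eq:Hardy}
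\beta^2\int\frac{\phi^2}{r^2}\le\int|\nabla\phi|^2,\qquad\phi\in H^1(\R^n).
\end{equation}
The constant $\beta^2$ is quadratic in $m$, whereas the bound in Proposition \ref{prop:bound} is linear. So, by \eqref{eq:growth}, there is $m_0$ such that for $m\ge m_0$ we have $\beta\ge\alpha$ and
\begin{equation}\label{eq:potential}
\lambda f'(u_\lambda)\le\frac{\beta^2}{2r^2},\qquad\frac{\lambda f(u_\lambda)}{1+u_\lambda}\le\frac{\beta^2}{2r^2}
\end{equation}
in every admissible domain. Set $n_0=m_0+\nu$ and fix any $m\ge m_0$. From now on constants may depend on $m$, but still not on $\tau$, $\ell$, $\Omega$ or $\lambda$. Letting $\lambda\uparrow\lambda^*$ in Proposition \ref{prop:bound} and using \eqref{eq:lambda}, we get $1+u^*\le Cr^{-\alpha}$. Since $\alpha p=\alpha+2$ and $r<2R$, it follows that
\begin{equation}\label{eq:upper}
u^*\le Cr^{-\beta},\qquad f(u^*)\le Cr^{-\beta-2}\qquad\text{in }\Omega.
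\end{equation}

If $u^*$ were bounded, it would be a classical solution. By \eqref{eq:Hardy} and \eqref{eq:potential}, the operator $-\Delta-\lambda^*f'(u^*)$ would be invertible. The implicit function theorem would then give classical solutions with $\lambda>\lambda^*$. We conclude that
\begin{equation}\label{eq:nonempty}
\Sigma(\Omega)\ne\emptyset\qquad\text{for all admissible }\Omega.
\end{equation}

\subsection*{Step 4 (No blow-up in the cold sections)}

We first show that blow-up points can be detected by averages.

\begin{lemma}\label{lem:mass}
There is $c_2>0$ such that, if $\Omega$ is admissible and $X_0\in\Sigma(\Omega)$, then
\[
\frac1{|B(X_0,\rho)|}\int_{B(X_0,\rho)}(1+u^*)\ge c_2\rho^{-\alpha}\qquad\text{for all }\rho>0 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma]
Let $U=1+u_\lambda$ with $\lambda<\lambda^*$. This function is Lipschitz on $\R^n$, and it satisfies both $-\Delta U\le\frac{\beta^2}{2r^2}U$ and $-\Delta U\le CU^p$ in the sense of distributions. Testing the first inequality with $U\zeta^2$ and using \eqref{eq:Hardy}, we obtain
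\[
\int|\nabla(U\zeta)|^2\le2\int U^2|\nabla\zeta|^2,\qquad\zeta\in C_c^1(\R^n).
\]
Take $\zeta=\zeta_0^{(n+2)/2}$, where $\zeta_0$ is a standard cutoff between concentric balls $B_1$ and $B_2$ of radii $1$ and $2$. The inequalities of Sobolev and H\"older give
\[
\|U\zeta\|_{\frac{2n}{n-2}}\le C\|U\zeta_0^{n/2}\|_2\le C\|U\zeta\|_{\frac{2n}{n-2}}^{\frac n{n+2}}\,\|U\|_{L^1(B_2)}^{\frac2{n+2}}.
\]
Since $p<2$, it follows that $\|U\|_{L^p(B_1)}\le C\|U\|_{L^1(B_2)}$. The same argument applies at every scale. Hence the mean $A(t)$ of $U$ over a ball $B(X,t)$ satisfies
\begin{equation}\label{eq:means}
A'(t)=\frac1{2t|B(X,t)|}\int_{B(X,t)}\left(t^2-|Y-X|^2\right)\Delta U(dY)\ge-Ct\,A(2t)^p .
\end{equation}

Suppose that the conclusion fails for the radius $4\rho$, and let $X\in B(X_0,\rho)$. Then $A(t)\le A_0:=4^nc_2\rho^{-\alpha}$ for $\rho\le t\le2\rho$. If $t<\rho$ and $A\le2A_0$ on $[t,2\rho]$, then \eqref{eq:means} gives
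\[
A(t)\le A_0+C\rho^2(2A_0)^p\le\left(1+Cc_2^{p-1}\right)A_0<2A_0,
\]
provided $c_2$ is small. By continuity $A\le2A_0$ on $(0,2\rho]$, so $U(X)\le2A_0$. Letting $\lambda\uparrow\lambda^*$, we see that $u^*$ is bounded near $X_0$, a contradiction.
\end{proof}

We will use the following comparison principle twice.

\begin{lemma}\label{lem:compare}
Let $G\subset\{r<2R\}$ be bounded and open, and let $Z=Br^{-\beta}\cosh(\kappa(y-y_0))$, where $B>0$ and $0\le\kappa\le\beta/(4R)$. Suppose that $W\in C^2(G)\cap C(\ol G)$, that $W\le Z$ on $\p G$, and that
\[
-\Delta W\le\frac{\beta^2}{2r^2}W+\frac{\beta^2}{4r^2}Z\qquad\text{wherever }W>0 .
\]
Then $W\le Z$ in $G$.
\end{lemma}

\begin{proof}[Proof of Lemma]
We have $-\Delta Z=(\beta^2/r^2-\kappa^2)Z\ge\frac{3\beta^2}{4r^2}Z$. The quotient $W/Z$ is continuous on $\ol G$ and vanishes where $r=0$. If its maximum $t$ exceeded $1$, it would be attained at a point of $G$ with $r>0$. At that point
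\[
0\le-\Delta(W-tZ)\le\frac{\beta^2}{4r^2}(1-t)Z<0. \qedhere
\]
\end{proof}

The next statement is our counterpart of the neck lemmas of \cite{ELR}.

\begin{prop}\label{prop:cold}
If $\ell$ is sufficiently large, the following holds for every $\tau\in\TT$ and every $\Omega$ that is admissible for $\tau$ and $\ell$. If $s$ is cold for $\tau$, then $\Sigma(\Omega)$ does not meet the hyperplane $\{y=\ell s\}$.
\end{prop}

\begin{proof}[Proof of Proposition]
Let $G=\Omega\cap\{|y-\ell s|<\gamma\ell\}$. By \eqref{eq:neck} we may regard $\psi=\psi_{\omega_s^{\rm cold}}$ as a function on $\ol G$. By \eqref{eq:hotcold} we have $0\le\psi<M$, so $-\Delta\psi=f(\psi)$. Let $W=u_\lambda-\psi$. Where $W>0$, the bound $\lambda\le1$, the convexity of $f$ and \eqref{eq:potential} give
\[
-\Delta W\le\lambda\left(f(u_\lambda)-f(\psi)\right)\le\lambda f'(u_\lambda)W\le\frac{\beta^2}{2r^2}W .
\]
Moreover $W\le0$ on $\p G\cap\p\Omega$, and $W\le Cr^{-\beta}$ on the two ends of $G$ by \eqref{eq:upper}. Apply Lemma \ref{lem:compare} with $\kappa=\beta/(4R)$ and let $\lambda\uparrow\lambda^*$. This yields
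\[
u^*\le M+Cr^{-\beta}\,\frac{\cosh(\kappa(y-\ell s))}{\cosh(\kappa\gamma\ell)}\qquad\text{for }|y-\ell s|<\gamma\ell .
\]
Fix $\rho\in(0,1)$ with $c_2\rho^{-\alpha}>M+2$. The function $r^{-\beta}$ is locally integrable. So for large $\ell$, the mean of $1+u^*$ over any ball of radius $\rho$ centered on $\{y=\ell s\}$ is at most $M+2$. By Lemma \ref{lem:mass}, the center is not a blow-up point.
\end{proof}

\subsection*{Step 5 (Simultaneous blow-up at all $N$ ripples)}

Fix $\ell$ as in Proposition \ref{prop:cold}. With $s=y/\ell\in I$, the set $\{r<2R\}\times D_{\tau,\ell}$ is the set on which the five smooth convex functions
\[
g_1=r^2-4R^2,\quad g_2=\frac{|z|^2}s-s,\quad g_{3,4}=\pm\xi-\frac\pi2\,\e h_{\eta_\tau(s)}(z),\quad g_5=(s-a)(s-b)
\]
are all negative. For a large constant $J$, define
\begin{equation}\label{eq:domain}
\Omega_\tau=\{\Phi_\tau<1\},\qquad\Phi_\tau=\sum_{i=1}^5e^{Jg_i}.
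\end{equation}
By compactness we can fix $J$ so that $\Phi_\tau\le1/2$ on $\{r\le R\}\times E_{\tau,\ell}$ for all $\tau$. The Hessian of $\Phi_\tau$ is positive definite. Indeed, the only common null direction of the Hessians of $g_1$, $g_3$ and $g_5$ is the $\xi$-direction, and $\p_\xi g_3\ne0$. Thus every $\Omega_\tau$ is smooth, uniformly convex and admissible. Put
\[
F_i=\{\tau\in\TT:\ \Sigma(\Omega_\tau)\text{ contains a point with }y/\ell\in I_i\}.
\]

\begin{lemma}\label{lem:closed}
Each $F_i$ is closed.
\end{lemma}

\begin{proof}[Proof of Lemma]
Let $\tau^j\in F_i$ converge to $\tau$, and choose $X_j\in\Sigma(\Omega_{\tau^j})$ with $y/\ell\in I_i$. We may assume that $X_j\to X$. All dilations below are centered at the point with $x=0$, $z=0$, $\xi=0$ and $y=\ell(a+b)/2$, where every $\Phi_\tau$ is at most $1/2$. The convex functions $\Phi_{\tau^j}$ converge to $\Phi_\tau$ uniformly on bounded sets. Hence there are numbers $t_j<1$ with $t_j\to1$ such that
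\[
\Omega_j':=t_j\Omega_{\tau^j}\subset\Omega_\tau\qquad\text{and}\qquad t_j\Omega_\tau\subset\Omega_{\tau^j}.
\]
The number $\lambda^*$ does not increase when the domain is enlarged, and $\lambda^*(t\Omega)=t^{-2}\lambda^*(\Omega)$. So $\lambda^*(\Omega_j')\to\lambda^*(\Omega_\tau)$.

Let $u'$ and $u$ be minimal solutions in $\Omega_j'$ and $\Omega_\tau$, with parameters $\lambda'$ and $\lambda$. The estimate \eqref{eq:potential} is invariant under our dilations, so it holds for $u'$. Where $W=u'-u$ is positive, \eqref{eq:upper} gives
\[
-\Delta W=\lambda'\left(f(u')-f(u)\right)+(\lambda'-\lambda)f(u)\le\frac{\beta^2}{2r^2}W+C|\lambda'-\lambda|\,r^{-\beta-2}.
\]
Since $W\le0$ on $\p\Omega_j'$, Lemma \ref{lem:compare} with $\kappa=0$ shows that $W\le C|\lambda'-\lambda|r^{-\beta}$. Letting both parameters increase to their extremal values, we find that
\[
u^*_{\Omega_j'}\le u^*_{\Omega_\tau}+o(1)\,r^{-\beta}\qquad\text{as }j\to\infty .
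\]
Apply Lemma \ref{lem:mass} at $X_j$, dilate by $t_j$, and let $j\to\infty$. We conclude that the mean of $1+u^*_{\Omega_\tau}$ over $B(X,\rho)$ is at least $c_2\rho^{-\alpha}$ for every $\rho>0$. So $X\in\Sigma(\Omega_\tau)$, and $\tau\in F_i$.
\end{proof}

The Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM} states that closed sets $F_1,\dots,F_N\subset\TT$ have a common point if each $\tau\in\TT$ belongs to some $F_i$ with $\tau_i>0$. This hypothesis holds here. Indeed, $\Sigma(\Omega_\tau)$ contains a point by \eqref{eq:nonempty}. By Proposition \ref{prop:cold}, the value of $y/\ell$ at that point is not cold, so it lies in some $I_i$ with $\tau_i>0$.

Take $\tau\in F_1\cap\dots\cap F_N$. Then $\Sigma(\Omega_\tau)$ meets each of the $N$ disjoint closed slabs $\{y/\ell\in I_i\}$, and by Proposition \ref{prop:cold} it is contained in their union. Therefore it has at least $N$ connected components.
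\end{proof}

\section{A thin tube that blows up along its whole core}\label{sec:tube}

In this section we construct the solution first and read off the domain from it. The solution is identified by the following criterion.

\begin{thm}[{Brezis--V\'azquez \cite[Thm.~3.1]{BV}}]\label{thm:BV}
Let $f$ satisfy \eqref{eq:class}, and let $u\in H_0^1(\Omega)$ be an unbounded weak solution of \eqref{eq:main} such that
\begin{equation}\label{eq:stable}
\lambda\int_\Omega f'(u)\phi^2\le\int_\Omega|\nabla\phi|^2\qquad\text{for all }\phi\in C_c^1(\Omega).
\end{equation}
Then $\lambda=\lambda^*$ and $u=u^*$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:tube}]
The notation here is independent of Section \ref{sec:convex}. Let $d$ be the distance to $S$ and let $\sigma=d^2$. We use the following standard facts, valid near $S$.
\begin{itemize}
\item The function $\sigma$ is real-analytic, and $|\nabla\sigma|^2=4\sigma$.
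\item The analytic function $a=\Delta\sigma-4$ equals $2(m-2)$ on $S$. Consequently $\Delta d=(m-1)/d+O(1)$.
\item Near each point of $S$, an analytic orthonormal normal frame gives analytic coordinates $(y,x)\in\R^{n-m}\times\R^m$ in which $\sigma=\sum x_j^2$. In these coordinates the vector field $E=\frac12\nabla\sigma\cdot\nabla$ is $\sum x_j\p_{x_j}$.
\end{itemize}
Since $\Delta\log\sigma=a/\sigma$, the function $u=w-\log\sigma$ solves $-\Delta u=e^u$ off $S$ exactly when
\begin{equation}\label{eq:w}
\sigma\Delta w+e^w=a .
\end{equation}
We solve \eqref{eq:w} by a series in powers of $\sigma$. This is the method of Hadamard's elementary solution \cite{Hadamard}; for nonlinear equations compare \cite{KL}.

\begin{lemma}\label{lem:series}
Equation \eqref{eq:w} has a real-analytic solution $w$ in a neighborhood of $S$, with $w=\log a+O(d^2)$.
\end{lemma}

\begin{proof}[Proof of Lemma]
We look for $w=\sum_{i\ge0}\sigma^iw_i$ with $w_0=\log a$. Define polynomials $P_i$ by the formal identity
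\[
\exp\Big(\sum_{i\ge1}w_it^i\Big)=1+\sum_{i\ge1}\big(w_i+P_i(w_1,\dots,w_{i-1})\big)t^i .
\]
The coefficients of $P_i$ are nonnegative, and in each of its monomials the indices add up to $i$. We have
\[
\sigma\Delta(\sigma^iw_i)=\sigma^i\left(4iEw_i+(4i^2+ia)w_i\right)+\sigma^{i+1}\Delta w_i .
\]
So it suffices to solve the transport equations
\begin{equation}\label{eq:transport}
Ew_i+c_iw_i=F_i,\qquad c_i=i+\frac{i+1}{4i}\,a,\qquad F_i=-\frac{\Delta w_{i-1}+aP_i(w_1,\dots,w_{i-1})}{4i},
\end{equation}
for $i\ge1$, and to prove that the series converges.

Fix a point of $S$ and coordinates $(y,x)$ centered there. Choose a polydisc in $\C^n$, of radius $\rho\le1$, on which $a$, $\log a$ and the coefficients of $\Delta$ are bounded and holomorphic, and $\Re a>0$. On this polydisc, \eqref{eq:transport} has the holomorphic solution
\[
w_i(y,x)=\int_0^1\exp\left(-\int_t^1c_i(y,sx)\,\frac{ds}s\right)F_i(y,tx)\,\frac{dt}t .
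\]
Since $\Re c_i\ge i$, it satisfies
\begin{equation}\label{eq:gain}
|w_i(y,x)|\le\frac1i\sup_{0\le t\le1}|F_i(y,tx)| .
\end{equation}
Along a real normal segment, every nonzero solution of the homogeneous equation is unbounded at $S$. So on real points the functions $w_i$ are real and do not depend on the chart.

We estimate them in the Nagumo norms $\|F\|_j=\sup\delta^j|F|$, where $\delta(Z)=\rho-\max_l|Z_l|$. Cauchy's estimate on discs of radius $\delta/(j+1)$ gives $\|\p_lF\|_{j+1}\le e(j+1)\|F\|_j$. Put $b_i=\|w_i\|_{2i}$. Then
\[
\|\Delta w_{i-1}\|_{2i}\le Ci^2b_{i-1},\qquad\|P_i(w_1,\dots,w_{i-1})\|_{2i}\le P_i(b_1,\dots,b_{i-1}).
\]
Because $\delta(y,tx)\ge\delta(y,x)$ for $0\le t\le 1$, \eqref{eq:transport} and \eqref{eq:gain} imply
\[
b_i\le C\big(b_{i-1}+P_i(b_1,\dots,b_{i-1})\big),
\]
with $C$ independent of $i$. By induction, $b_i$ is at most the $i$th Taylor coefficient of the solution $B(t)$ of
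\[
B=Ct(b_0+B)+C(e^B-1-B),\qquad B(0)=0,
\]
for every $i\ge1$. This solution is analytic near $0$ by the implicit function theorem. Hence $b_i\le C_1^i$ for some $C_1$, and $\sum\sigma^iw_i$ converges uniformly on a complex neighborhood of the chosen point. The local sums agree on overlaps, so they define $w$ near $S$.
\end{proof}

Choose $d_0>0$ so small that $de^{-w/2}$ has positive derivative along each normal segment in $\{d\le d_0\}$. For small $\e>0$ define
\[
\Omega=\{d<d_0,\ de^{-w/2}<\e\},\qquad u=w-2\log(d/\e).
\]
Each normal segment crosses $\p\Omega$ once, transversally, at a distance $O(\e)$ from $S$. So $\Omega$ is a connected tubular neighborhood of $S$ with analytic boundary. We have $u>0$ in $\Omega$, $u=0$ on $\p\Omega$, and
\[
-\Delta u=\frac{e^w}{d^2}=\e^{-2}e^u\qquad\text{in }\Omega\setminus S .
\]
Since $|\nabla u|\le C/d$ and $m>2$, we have $u\in H_0^1(\Omega)$ and $e^u\in L^1(\Omega)$. Cutting off a test function at distance $t$ from $S$ causes an error $O(t^{m-2})$. So $u$ is a weak solution of \eqref{eq:main} in all of $\Omega$, with $\lambda=\e^{-2}$.

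It remains to check \eqref{eq:stable}. Let $\beta=(m-2)/2$. The hypothesis $m\ge10$ says that $2(m-2)\le\beta^2$, and hence
\[
\lambda e^u=\frac{e^w}{d^2}\le\frac{\beta^2}{d^2}+\frac Cd ,
\]
with $C$ independent of $\e$. For any fixed $\gamma$ we have $-\Delta d^{-\gamma}=\gamma(m-2-\gamma)d^{-\gamma-2}+O(d^{-\gamma-1})$. We apply this with $\gamma=\beta$ and $\gamma=\beta-\frac12$. For small $\e$, the positive function $Z=d^{-\beta}(1-\sqrt d)$ then satisfies
\[
-\Delta Z=\frac{\beta^2}{d^2}Z+\frac14d^{-\beta-3/2}+O(d^{-\beta-1})\ge\lambda e^uZ\qquad\text{in }\Omega\setminus S.
\]
Multiplying by $\phi^2/Z$ and integrating by parts gives \eqref{eq:stable} for $\phi$ supported away from $S$. The same cutoff as before extends it to all $\phi\in C_c^1(\Omega)$.

By Theorem \ref{thm:BV}, $u$ is the extremal solution of $\Omega$. Its blow-up set is exactly $S$.
\end{proof}

\begin{remark}
The curvature correction can be read off from Lemma \ref{lem:series}. If $H$ denotes the trace of the second fundamental form of $S$, then $a=2(m-2)-2H\cdot x+O(d^2)$. So in the direction of a unit normal $\theta$, the boundary of $\Omega$ lies at distance
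\[
\rho-\frac{H\cdot\theta}{2(m-2)}\,\rho^2+O(\rho^3),\qquad\rho=\e\sqrt{2(m-2)},
\]
from $S$. To this order, $\Omega$ is a round tube whose center is moved toward the outside of each bend.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Brezis} H. Brezis, \emph{Is there failure of the inverse function theorem?}, in: Morse theory, minimax theory and their applications to nonlinear differential equations, International Press, 2003, 23--33.

\bibitem{BV} H. Brezis and J. L. V\'azquez, \emph{Blow-up solutions of some nonlinear elliptic problems}, Rev. Mat. Univ. Complut. Madrid \textbf{10} (1997), 443--469.

\bibitem{CC} X. Cabr\'e and S. Chanillo, \emph{Stable solutions of semilinear elliptic problems in convex domains}, Selecta Math. (N.S.) \textbf{4} (1998), 1--10.

\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton and J. Serra, \emph{Stable solutions to semilinear elliptic equations are smooth up to dimension 9}, Acta Math. \textbf{224} (2020), 187--252.

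\bibitem{Davey} B. Davey, \emph{Parabolic theory as a high-dimensional limit of elliptic theory}, Arch. Ration. Mech. Anal. \textbf{228} (2018), 159--196.

\bibitem{DD} J. D\'avila and L. Dupaigne, \emph{Perturbing singular solutions of the Gelfand problem}, Commun. Contemp. Math. \textbf{9} (2007), 639--680.

\bibitem{dDP} J. de Dios Pont, \emph{Convex sets can have interior hot spots}, arXiv:2412.06344.

\bibitem{ELR} P. Edwards, E. Lundberg and K. Ramachandran, \emph{Counterexamples to Magnanini's conjecture concerning critical points of the torsion function}, arXiv:2608.17081.

\bibitem{FF} A. Figalli and F. Franceschini, \emph{Stable semilinear elliptic equations: $\varepsilon$-regularity \`a la Brezis and dimensional bounds for the singular set}, arXiv:2606.21546.

\bibitem{FS} L. Friedlander and M. Solomyak, \emph{On the spectrum of the Dirichlet Laplacian in a narrow strip}, Israel J. Math. \textbf{170} (2009), 337--354.

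\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. \textbf{68} (1979), 209--243.

\bibitem{GS} B. Gidas and J. Spruck, \emph{A priori bounds for positive solutions of nonlinear elliptic equations}, Comm. Partial Differential Equations \textbf{6} (1981), 883--901.

\bibitem{Hadamard} J. Hadamard, \emph{Lectures on Cauchy's problem in linear partial differential equations}, Yale University Press, 1923.

\bibitem{JL} D. D. Joseph and T. S. Lundgren, \emph{Quasilinear Dirichlet problems driven by positive sources}, Arch. Rational Mech. Anal. \textbf{49} (1973), 241--269.

\bibitem{KL} S. Kichenassamy and W. Littman, \emph{Blow-up surfaces for nonlinear wave equations, I}, Comm. Partial Differential Equations \textbf{18} (1993), 431--452.

\bibitem{KKM} B. Knaster, C. Kuratowski and S. Mazurkiewicz, \emph{Ein Beweis des Fixpunktsatzes f\"ur $n$-dimensionale Simplexe}, Fund. Math. \textbf{14} (1929), 132--137.

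\bibitem{MP} R. Mazzeo and F. Pacard, \emph{A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis}, J. Differential Geom. \textbf{44} (1996), 331--370.

\bibitem{Wang} K. Wang, \emph{Partial regularity of stable solutions to the Emden equation}, Calc. Var. Partial Differential Equations \textbf{44} (2012), 601--610; erratum, ibid. \textbf{47} (2013).

\bibitem{YZ} B. Yu and Y. Zhou, \emph{Singular extremal solutions on thin ellipsoids with varying nonlinearities}, arXiv:2609.06673.

\bibitem{Zhang} Y. R.-Y. Zhang, \emph{Strictly stable solutions in uniformly convex planar domains may have nonconvex superlevel sets}, arXiv:2607.06031.

\bibitem{Prescribed} \emph{A sufficient condition for singular extremal solutions on a prescribed domain}, preprint, arXiv:2612.08423.

\end{thebibliography}

\end{document}
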